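\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.03in]{geometry}
\usepackage{booktabs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
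\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cG}{\mathcal G}
\newcommand{\bH}{\mathbf H}\newcommand{\dd}{\mathrm d}

\title[Elliptic fibrations, periods, and modularity]{Elliptic fibrations, periods, and the modularity of all ALG/ALG$^*$ gravitational instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C26; Secondary 14D21, 14J27, 53C21}
\keywords{Gravitational instantons, Hitchin metric, elliptic fibration, period map, modularity conjecture}

\begin{document}
\begin{abstract}
We realize every ALG gravitational instanton of type $D_4$, after scaling, as a rank-two Hitchin moduli space on the four-punctured sphere. With Cao's theorems for the other ten types, this proves Boalch's modularity conjecture. Conversely, we show that a nonflat smooth four-dimensional Hitchin system with proper Hitchin map is ALG or ALG$^*$, for any curve, structure group and pole data. Both results use a holomorphic criterion: a complete nonflat hyperk\"ahler four-manifold is ALG or ALG$^*$ exactly when it has a nonconstant proper holomorphic function of polynomial growth. The criterion replaces the comparison with the semiflat metric, and it applies at the equal weights needed to fill the $D_4$ period domain.
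\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Hitchin moduli spaces of dimension four}

The moduli space of solutions to Hitchin's equations carries a hyperk\"ahler $L^2$ metric~\cite{Hitchin87}. Simpson extended the correspondence with Higgs bundles to tame singularities~\cite{Simpson90}. The metric was constructed for tame poles by Konno and Nakajima~\cite{Konno93,Nakajima96}, and for wild poles by Biquard--Boalch~\cite{BB04}. The invariant polynomials of the Higgs field define the Hitchin map, which takes values in a finite-dimensional vector space of tuples of meromorphic differentials.

Fix a compact Riemann surface, a compact structure group, and tame or wild singular data at finitely many points. We call the resulting moduli space, with its hyperk\"ahler $L^2$ metric, a \emph{Hitchin moduli surface} if it is a smooth connected manifold of real dimension four and its Hitchin map is proper onto an affine algebraic curve. These are the usual properties of a smooth Hitchin system with one degree of freedom~\cite{Yokogawa93,Markman94}.

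The ends of such surfaces have been studied family by family, through gluing constructions for large Higgs fields. Fredrickson--Mazzeo--Swoboda--Weiss treated strongly parabolic bundles on the four-punctured sphere~\cite{FMSW22}. Chen--Li treated rank-two irregular bundles~\cite{CL24}. Cao treated all admissible parameters in seven wild families of rank two and three tame families of higher rank~\cite{Cao26a,Cao26b}.

\subsection{Gravitational instantons and the modularity conjecture}

A gravitational instanton is a complete, noncompact, nonflat hyperk\"ahler four-manifold whose energy $\int|\Rm|^2$ is finite. Sun--Zhang proved that it is ALE, ALF, ALG, ALG$^*$, ALH$^*$ or ALH~\cite[Theorem~1.2]{SZ24}. The volume of a ball of large radius $s$ is then comparable to $s^4$, $s^3$, $s^2$, $s^2$, $s^{4/3}$ or $s$, respectively. The ALG and ALG$^*$ instantons fall into the eleven types of Table~\ref{tab:types}~\cite{Hein12,CC21,CVZ23,CV24}. Boalch's modularity conjecture asserts that each of these instantons is a Hitchin moduli space; see~\cite[Conjecture~1.2]{FMSW26} and the list in~\cite[Section~4.1]{Boalch18}.

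\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lllll@{}}
\toprule
Type & End & Rank & Poles on $\PP^1$ & Realization\\
\midrule
$A_0,A_1,A_2$ & ALG, $\beta=\frac56,\frac34,\frac23$ & $2$ & at least one wild & \cite[Theorem~1.1]{Cao26a}\\[3pt]
$D_0,\dots,D_3$ & ALG$^*$, $\nu=4,3,2,1$ & $2$ & at least one wild & \cite[Theorem~1.1]{Cao26a}\\[3pt]
$D_4$ & ALG, $\beta=\frac12$ & $2$ & four tame & Theorem~\ref{thm:D4}\\[3pt]
$E_6,E_7,E_8$ & ALG, $\beta=\frac13,\frac14,\frac16$ & $3,4,6$ & three tame & \cite[Theorem~1.6]{Cao26b}\\
\bottomrule
\end{tabular}
\medskip
\caption{The eleven families. The cone angle of an ALG end is $2\pi\beta$, and an ALG$^*$ end is compactified by a fiber of type $I_\nu^*$.}
\label{tab:types}
\end{table}

The two theorems of Cao cited in the table state that every instanton of the indicated types is, up to homothety and hyperk\"ahler rotation, a member of the indicated family. The remaining type $D_4$ is the only one whose torus at infinity has a free modulus. For this type Fredrickson--Mazzeo--Swoboda--Weiss computed the periods when the weights at each pole are distinct, and showed that they fill an open dense proper subset of the period domain~\cite[Theorems~4.1 and~9.2]{FMSW26}. They announced the ALG property for nonzero residues as the subject of a companion paper. The missing periods are the subject of their Conjecture~1.5.

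We settle the type $D_4$, including the missing periods, and prove the converse of the conjecture.

\begin{theorem}\label{thm:main}
For a connected nonflat hyperk\"ahler four-manifold $M$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $M$ is an ALG or ALG$^*$ gravitational instanton.
\item Up to homothety and hyperk\"ahler rotation, $M$ is a member of one of the eleven families in Table~\ref{tab:types}.
\item Up to homothety and hyperk\"ahler rotation, $M$ is a Hitchin moduli surface.
\item $M$ is complete and, in one of its complex structures, has a nonconstant proper holomorphic function of polynomial growth.
\end{enumerate}
The identifications in \textup{(ii)} and \textup{(iii)} preserve the ordered hyperk\"ahler triples.
\end{theorem}

The implication (i)$\Rightarrow$(ii) is quoted from~\cite{Cao26a,Cao26b} for the ten types other than $D_4$. The implication (iii)$\Rightarrow$(ii) shows that higher rank, higher genus and other structure groups give no further nonflat metrics. In particular, no instanton of the other four classes is a Hitchin moduli surface.

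To state the result for $D_4$, fix distinct points $p_1,\dots,p_4\in\C$ and put $Q(z)=\prod_j(z-p_j)$. The $24$ vectors of length two in $\Z^4$ form a root system of type $D_4$,
\[
 \cR=\{\pm2e_j\}\cup\{(\pm1,\pm1,\pm1,\pm1)\}.
\]
The admissible parameter domain is
\begin{equation}\label{eq:domain}
 \cP=\{\xi=(\alpha,m)\in\R^4\times\C^4:\ (r\cdot\alpha,\,r\cdot m)\notin\Z\times\{0\}\text{ for all }r\in\cR\}.
\end{equation}
Let $\cM_\xi$ be the $\SU(2)$ Hitchin moduli space on $\PP^1$ with weights $\pm\alpha_j$ and residue eigenvalues $\pm m_j$ at $p_j$. When $2\alpha_j\in\Z$ the two weights agree modulo $\Z$. In that case $m_j\neq0$, and we prescribe the conjugacy class of the residue, as in~\cite{BB04,Cao26a}. We write $\Omega_I=\omega_J+i\omega_K$ and denote the class of a smooth Hitchin fiber by $F$. A \emph{root} is an integral homology class of square $-2$.

\begin{theorem}\label{thm:D4}
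\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $\xi\in\cP$, the space $\cM_\xi$ is an ALG gravitational instanton of type $D_4$. Its torus at infinity is the elliptic curve $y^2=Q(z)$.
\item The groups $H_2(\cM_\xi;\Z)$ form a constant local system $\bH$ on $\cP$. There is a homomorphism $(r,n):\bH\to\Z^4\times\Z$, sending $F$ to $(0,1)$ and the roots bijectively to $\cR\times\Z$, such that
\begin{equation}\label{eq:periods}
 \frac1{4\pi^2}\int_\gamma(\omega_I,\Omega_I)=\bigl(r(\gamma)\cdot\alpha+n(\gamma),\ -2i\,r(\gamma)\cdot m\bigr).
\end{equation}
The period map is a bijection from $\cP$ onto the set of homomorphisms $\bH\to\R\times\C$ that send $F$ to $(4\pi^2,0)$ and vanish on no root.
\item Every ALG gravitational instanton of type $D_4$ is, up to homothety and hyperk\"ahler rotation, isomorphic to $\cM_\xi$ for some $p_1,\dots,p_4$ and some $\xi\in\cP$.
\end{enumerate}
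\end{theorem}

Part (c) fails if equal weights are excluded; see Remark~\ref{rem:boundary}.

\subsection{A holomorphic criterion at infinity}

The analytic input concerns an arbitrary complete hyperk\"ahler metric. It makes no assumption on curvature, volume growth or topology.

\begin{theorem}\label{thm:energy}
Let $M$ be a complete connected nonflat hyperk\"ahler four-manifold, and let $u:M\to\C$ be nonconstant, proper and $I$-holomorphic. The Stein factorization of $u$ is an elliptic fibration over $\C$ with at most twelve singular fibers, and $M$ is a gravitational instanton. It is ALG or ALG$^*$ if $u$ has polynomial growth, and ALH or ALH$^*$ otherwise.
\end{theorem}

Ozuch recently proved that a complete Ricci-flat four-manifold with finite second Betti number has finite energy~\cite{Ozuch26}. Once the number of singular fibers is bounded, the finiteness of the energy in Theorem~\ref{thm:energy} is a case of that theorem. We include a direct proof, which the fibration makes short and which does not use~\cite{Ozuch26}.

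\subsection{Proof strategy and organization}

Section~\ref{sec:harmonic} estimates the harmonic function $\log|u|$ in terms of volume growth. The estimates are of the kind obtained by Li--Tam for Green's functions~\cite{LT95}. In Section~\ref{sec:energy} they show that the discriminant of the fibration is a polynomial and that the local universal covers along a sequence of level sets are noncollapsed. The use of these covers follows~\cite{GTZ13,NZ16}. Polynomial growth of the Hitchin map is read directly from the $L^2$ metric.

Our ALG charts are not constructed in families. Section~\ref{sec:torelli} therefore puts the Torelli theorem of Chen--Viaclovsky--Zhang in a form that needs only topological transport, using Dehn twists as in~\cite{FMSW26,Cao26a}. Section~\ref{sec:family} identifies the end of $\cM_\xi$. In Section~\ref{sec:periods}, the argument of Duistermaat--Heckman~\cite{DH82} shows that the periods are affine on all of $\cP$. This approach is suggested in the introduction of~\cite{FMSW26}, where it is attributed to Zimet, and Dimakis--Fredrickson--Yae proved affine variation on the generic parabolic locus~\cite{DFY26}. The constant term is then forced by the nonvanishing of the root periods. Section~\ref{sec:realization} completes the proofs.

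\section{Proper harmonic functions}\label{sec:harmonic}

In this section $M$ is a complete four-manifold with nonnegative Ricci curvature and exactly one end. Let $\rho$ be the distance from a basepoint, and put
\[
 B_s=\{\rho<s\},\qquad v(s)=\Vol B_s,\qquad \sigma(s)=s^2/v(s).
\]
Positive constants $c,C$ may change from line to line. We use Bishop--Gromov comparison, the mean value inequality for nonnegative subharmonic functions, and the Cheng--Yau Harnack inequality; see~\cite{Li12}. Volume comparison from a distant point gives the Calabi--Yau inequality
\begin{equation}\label{eq:linear}
 v(s')\ge c\,(s'/s)\,v(s)\qquad(s'\ge s).
\end{equation}

Let $N_s$ be the unbounded component of $M\setminus\overline B_s$. Its complement is compact, because only finitely many components of $M\setminus\overline B_s$ meet $\{\rho=s+1\}$.

\begin{lemma}\label{lem:scales}
There are $C>0$ and $s_i\to\infty$ with $M\setminus N_{s_i}\subset B_{Cs_i}$.
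\end{lemma}

\begin{proof}
Let $f(s)$ be the maximum of $\rho$ on $M\setminus N_s$, and suppose that $f(s)/s\to\infty$. Choose $x\notin N_s$ with $\rho(x)=D:=f(s)$. Choose $q_1\notin N_{2D}$ and $q_2\in N_{2D}$ with $\rho(q_k)\ge f(2D)$. A minimizing geodesic from $q_1$ to $q_2$ meets $\overline B_{2D}$, so it passes within $3D$ of $x$. The Abresch--Gromoll excess estimate~\cite{AG90} gives, as $s\to\infty$,
\[
 e:=d(x,q_1)+d(x,q_2)-d(q_1,q_2)\le8\Bigl(\frac{(3D)^4}{f(2D)-D}\Bigr)^{1/3}=o(D).
\]
Both $q_k$ lie in $N_s$, since $\rho(q_k)>f(s)$. Every path from $x$ to $q_k$ thus meets $\overline B_s$, and $d(x,q_k)\ge D+\rho(q_k)-2s$. Hence $e\ge2D-4s$, a contradiction.
\end{proof}

Let $h:M\to[0,\infty)$ be proper, locally Lipschitz, and harmonic where it is positive. Assume that the level sets $\{h=t\}$, $t>0$, are connected. The flux $\kappa=\int_{\{h=t\}}|\nabla h|>0$ is the same for all regular values $t>0$, so
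\begin{equation}\label{eq:coarea}
 \int_{\{t<h<t'\}}|\nabla h|^2=\kappa(t'-t)\qquad(0\le t<t').
\end{equation}
Write $h_+(s)=\max_{\overline B_s}h$.

\begin{proposition}\label{prop:harmonic}
For a fixed large $s_0$ and all sufficiently large $s$, the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\nabla h|\le Cs/v(s)$ on $M\setminus B_{s/2}$.
\item $h\ge h_+(s)-C\sigma(s)$ on $M\setminus B_s$.
\item $h_+(s)\ge c\sum_{s_0\le2^k\le s}\sigma(2^k)\ge c\,\sigma(s)$.
\item For the sequence of Lemma~\ref{lem:scales}, $h\ge c\,h_+(s_i)$ on $M\setminus B_{Cs_i}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\rho(x)=s$. Choose $y\in\overline B(x,s/4)$ maximizing $(s/4-d(x,y))^3|\nabla h|(y)$; we may assume that the maximum is positive. Put $G=|\nabla h|(y)$ and $2\ell=s/4-d(x,y)$. On $B(y,\ell)$ we have $|\nabla h|\le8G$, so $h$ oscillates there by at most $16G\ell$. The function $|\nabla h|^2$ is subharmonic by Bochner's formula. The mean value inequality, \eqref{eq:coarea} and volume comparison give
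\[
 G^2\le\frac{CG\ell}{\Vol B(y,\ell)}\le\frac{CGs^4}{\ell^3v(s)}.
\]
Thus $\ell^3G\le Cs^4/v(s)$, and the choice of $y$ gives $|\nabla h|(x)\le Cs/v(s)$. Volume doubling and~\eqref{eq:linear} extend this bound to $M\setminus B_{s/2}$.

(b) Summing (a) over dyadic annuli gives $\int_{B_{2s}}|\nabla h|\le Cs$. By Buser's Poincar\'e inequality~\cite{Buser82}, the mean $b$ of $h$ on $B_{2s}$ satisfies $\int_{B_{2s}}|h-b|\le Cs^2$. If $\rho(x)=s$, then $B(x,s/4)$ has volume at least $cv(s)$, and $h$ oscillates on it by at most $C\sigma(s)$. Hence $|h(x)-b|\le C\sigma(s)$. By properness and the maximum principle, both $h_+(s)$ and the minimum of $h$ on $M\setminus B_s$ are attained where $\rho=s$.

(c) Let $S$ be the sum. Let $\chi$ be the function of $\rho$ that vanishes near zero, increases linearly by $\sigma(2^k)$ on $[2^{k-1},2^k]$ for each $k$ in the sum, and then remains constant. We have $\int|\nabla\chi|^2\le4S$, and the divergence theorem gives $\int\langle\nabla h,\nabla\chi\rangle=\kappa S$. By Cauchy--Schwarz and~\eqref{eq:coarea}, $\kappa^2S^2\le4S\kappa h_+(s)$. The second inequality follows by keeping the last term of the sum.

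(d) Put $h_-(s)=\inf_{N_s}h$, which tends to infinity. If $h_-(s)<t<h_+(s)$, the connected set $\{h=t\}$ meets both $N_s$ and $\overline B_s$, so it meets the sphere $\{\rho=s\}$. This sphere is covered by a bounded number of balls of radius $s/8$ centered on it. On each of them $\log h$ has bounded oscillation, by the Harnack inequality. Hence $\log h_+(s)-\log h_-(s)\le C$. Now apply Lemma~\ref{lem:scales}.
\end{proof}

\section{Complete metrics on elliptic fibrations}\label{sec:energy}

Let $M$ and $u$ be as in Theorem~\ref{thm:energy}. By the splitting theorem $M$ has one end, since a Ricci-flat three-manifold is flat.

Consider the Stein factorization $M\to B\to\C$. The fundamental group of the open Riemann surface $B$ is free and is a quotient of $\pi_1(M)$. Finitely generated subgroups of $\pi_1(M)$ have polynomial growth by Milnor's theorem, so $\pi_1(B)$ is cyclic. Yau's Liouville theorem excludes the disk, the punctured disk and the annuli. The case $B=\C^*$ would give two ends. Thus $B=\C$ and the map $B\to\C$ is a polynomial. We may therefore assume that $u$ has connected fibers. Section~\ref{sec:harmonic} then applies to $h=\max(\log|u|,0)$.

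\subsection{The period lattices}

Write $F_a=u^{-1}(a)$ and $|\dd u|=|\nabla\Rea u|$, so that $|\nabla h|=|\dd u|/|u|$ where $h>0$. The complex flow of the $\Omega_I$-Hamiltonian vector field of $u$ identifies a regular fiber with a torus $\C/\Lambda_a$. In the time coordinate $\zeta$, the induced metric is $|\dd u|^2|\dd\zeta|^2$. Let $\mathsf A=\int_{F_a}\omega_I$ be the common area of the fibers, and let $\mu(a)$ be the covolume of $\Lambda_a$. With the coarea formula we obtain
\begin{equation}\label{eq:mu}
 \mathsf A=\int_{\C/\Lambda_a}|\dd u|^2\,\dd^2\zeta,\qquad
 \mu(a)=\int_{F_a}|\dd u|^{-2}\omega_I,\qquad
 \Vol u^{-1}(D)=\int_D\mu(a)\,\dd^2a .
\end{equation}

\begin{lemma}\label{lem:lattice}
The function $u$ has at most twelve critical values. There are $\beta,\nu\ge0$ such that, for large $t=\log|a|$ and $L(t)=1+\nu t$, a reduced basis of $\Lambda_a$ satisfies
\begin{equation}\label{eq:lattice}
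 |a\lambda_1|\asymp e^{\beta t},\qquad |a\lambda_2|\asymp e^{\beta t}L(t),\qquad
 |a|^2\mu(a)\asymp w(t):=e^{2\beta t}L(t).
\end{equation}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:harmonic}(a) and~\eqref{eq:linear}, $|\nabla h|$ is bounded. The first identity in~\eqref{eq:mu} gives
\begin{equation}\label{eq:mulower}
 |a|^2\mu(a)\ge c
\end{equation}
for large regular values $a$. The modular discriminant $\Delta(a)$ of $\Lambda_a$ is holomorphic and nonzero off the discrete set of critical values. Since the discriminant is a cusp form of weight twelve, $|\Delta|\le C\mu^{-6}$.

Let $x_0$ be a critical point and $a_0=u(x_0)$. As $a\to a_0$, the fibers converge as currents to the divisor of $u-a_0$. Near $x_0$ we have $|\dd u|\le Cd(\cdot,x_0)$, and the area of $F_{a_0}\cap B(x_0,\ell)$ is at least $c\ell^2$ for small $\ell$. Thus $|\dd u|^{-2}$ is not integrable on $F_{a_0}$, and $\mu(a)\to\infty$ by lower semicontinuity. Consequently $\Delta$ is entire and vanishes exactly at the critical values. By~\eqref{eq:mulower} it is a polynomial of degree $d\le12$.

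Let $\tau=\lambda_2/\lambda_1$ lie in the standard fundamental domain. The Schwarz lemma on a punctured neighborhood of infinity gives $\Ima\tau\le C\log|a|$. Hence $j(\tau)$ is meromorphic at infinity, with a pole of some order $\nu\ge0$. The expansions at the cusp give $|\tau|\asymp\Ima\tau\asymp L(t)$ and $|\lambda_1|^{12}|\Delta(a)|\asymp|a|^{-\nu}$. This proves~\eqref{eq:lattice} with $\beta=1-(d+\nu)/12$. Finally, $\beta\ge0$ by~\eqref{eq:mulower}.
\end{proof}

By~\eqref{eq:mu} and~\eqref{eq:lattice}, for large $t$,
\begin{equation}\label{eq:sublevel}
 \Vol\{h<t\}\asymp
 \begin{cases}w(t),&\beta>0,\\ t\,w(t),&\beta=0.\end{cases}
\end{equation}

\subsection{Curvature near a sequence of level sets}

\begin{lemma}\label{lem:levels}
There are $t_i\to\infty$ such that $|\nabla h|^2\le C/w(t_i)$ on $\{h\ge t_i-2\}$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:harmonic}(a) gives $|\nabla h|^2\le C\sigma(s)/v(s)$ on $\{h>h_+(s)\}$. It suffices to find arbitrarily large $s$ with
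\begin{equation}\label{eq:good}
 v(s)\ge c\,\sigma(s)\,w(h_+(s)),
\end{equation}
and to take the corresponding values of $h_+(s)+3$.

Part (d) and volume doubling give $v(s_i)\ge c\Vol\{h<c\,h_+(s_i)\}$. If $\beta=0$, this bound, \eqref{eq:sublevel} and part (c) prove~\eqref{eq:good} for $s=s_i$. If $\beta>0$, the same bound and $v(s_i)\le Cs_i^4$ give $h_+(s_i)\le C\log s_i$. By (c), $\sigma$ is then bounded along a sequence of dyadic radii $s\to\infty$. For these radii, (b) gives $\{h<h_+(s)-C\}\subset B_s$, and~\eqref{eq:good} follows from~\eqref{eq:sublevel}.
\end{proof}

\begin{lemma}\label{lem:curvature}
On $\{|h-t_i|\le1\}$ we have $|\Rm|\le C/w(t_i)$, with $C$ independent of $i$.
\end{lemma}

\begin{proof}
Put $\ell=w(t_i)^{1/2}$ and $L=L(t_i)$, so that $1\le L\le\ell^2$. Let $|h(x)-t_i|\le1$ and $a=u(x)$. Let $D$ be the disk of radius $|a|/2$ about $a$, and put $Y=u^{-1}(D)$. For large $i$ the disk consists of regular values, and $|\dd u|\le C|a|/\ell$ on $Y$. In particular, $\overline B(x,4\epsilon\ell)\subset Y$ for a fixed small $\epsilon>0$.

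\emph{Step 1: Short loops.} By~\eqref{eq:lattice}, the flow lines with periods $\lambda_1$ and $\lambda_2$ through any point of $Y$ have lengths at most $CL^{-1/2}$ and $CL^{1/2}$. The fibers in $Y$ have diameter at most $CL^{1/2}\le C\ell$.

\emph{Step 2: Volume.} Lift a segment $[a,b]\subset D$ orthogonally to the fibers. The horizontal spaces are also $\omega_I$-orthogonal to the fibers, so parallel transport preserves their area forms. By Cauchy--Schwarz and~\eqref{eq:mu}, the average length of the lifts is
\[
 \frac1{\mathsf A}\int_{[a,b]}\Bigl(\int_{F_z}|\dd u|^{-1}\omega_I\Bigr)|\dd z|
 \le\int_{[a,b]}\bigl(\mu(z)/\mathsf A\bigr)^{1/2}|\dd z|\le C\ell .
\]
With Step~1 this gives $Y\subset B(x,C\ell)$. Since $\Vol Y\asymp\ell^2$, volume comparison yields $\Vol B(x,\epsilon\ell)\ge c\ell^2$.

\emph{Step 3: The universal cover.} The universal cover $\widetilde Y$ is diffeomorphic to $\R^4$, with deck group $\Z^2$. Let $\tilde x$ be a lift of $x$. By Step~1, the number of deck transformations moving $\tilde x$ by at most $\epsilon\ell$ is at least $c(\ell L^{1/2})(\ell L^{-1/2})=c\ell^2$. Each point of $B(x,\epsilon\ell)$ has at least that many lifts in $B(\tilde x,2\epsilon\ell)$. Thus $\Vol B(\tilde x,2\epsilon\ell)\ge c\ell^4$. The ball $B(\tilde x,4\epsilon\ell)$ is relatively compact in $\widetilde Y$, so volume comparison gives
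\begin{equation}\label{eq:noncollapsed}
 \Vol B(y,s)\ge cs^4\qquad\text{for }y\in B(\tilde x,\epsilon\ell),\quad s\le3\epsilon\ell.
\end{equation}

\emph{Step 4: Exclusion of bubbles.} Suppose that $\ell^2|\Rm|(x)\to\infty$ along a sequence. Choose $y$ maximizing $(\epsilon\ell-d(\tilde x,y))^2|\Rm|(y)$ on $\overline B(\tilde x,\epsilon\ell)$, and rescale so that $|\Rm|(y)=1$. The curvature is then at most four on balls about $y$ whose radii tend to infinity. By~\eqref{eq:noncollapsed}, a subsequence converges smoothly to a complete nonflat hyperk\"ahler four-manifold with Euclidean volume growth. Such a manifold has finite energy~\cite[Theorem~1.13]{CN15} and is ALE~\cite{BKN89}. By~\cite{Kronheimer89} it is diffeomorphic to the minimal resolution of a Kleinian singularity, so it contains a sphere of self-intersection $-2$. A neighborhood of this sphere embeds in $\widetilde Y\cong\R^4$, which is impossible.
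\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Keep the notation above, with $\log|a|=t_i$. Interior estimates for the harmonic function $u$ on $\widetilde Y$ give $|\nabla^2u|\le C|a|/\ell^2$ on $F_a$. The flow has speed $|\dd u|$, so the derivative of $\log|\dd u|$ in the coordinate $\zeta$ is at most $C|\nabla^2u|$. The oscillation of $\log|\dd u|$ on $F_a$ is therefore at most
\[
 C|a\lambda_2|/\ell^2\le Ce^{-\beta t_i}\le C.
\]
By~\eqref{eq:mu} and~\eqref{eq:lattice}, $|\nabla h|\asymp1/\ell$ on $\{h=t_i\}$. This hypersurface has second fundamental form $|\mathrm{II}|\le C/\ell$. Its volume is at most $C\ell$, because the flux is constant. The Chern--Gauss--Bonnet formula for a Ricci-flat metric gives
\[
 \frac1{32\pi^2}\int_{\{h\le t_i\}}|\Rm|^2\le\chi(\{h\le t_i\})+C\int_{\{h=t_i\}}\bigl(|\Rm||\mathrm{II}|+|\mathrm{II}|^3\bigr).
\]
The last integral is at most $C\ell^{-2}\le C$. The Euler characteristic is constant for large $i$, by Lemma~\ref{lem:lattice}. Hence $M$ has finite energy and belongs to one of the six classes of Sun--Zhang.

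If $v(s)\ge cs^3$, Proposition~\ref{prop:harmonic}(a) makes $h$ bounded, so $M$ is neither ALE nor ALF. In the ALG and ALG$^*$ cases it gives $h_+(s)\le C\log s$, so $u$ has polynomial growth. In the ALH and ALH$^*$ cases part (c) gives $h_+(s)\ge cs^{2/3}$, so it does not.
\end{proof}

\subsection{Growth of the Hitchin map}

\begin{proposition}\label{prop:growth}
A Hitchin moduli surface is complete and has a nonconstant proper $I$-holomorphic function of polynomial growth.
\end{proposition}

\begin{proof}
Choose a closed coordinate disk $D$ away from the poles and write $\Phi=\varphi\,\dd z$ there. The function $\mathsf n=\|\varphi\|_{L^2(D)}$ is invariant under unitary gauge transformations. Along the horizontal lift of a path in the moduli space, its rate of change is at most $\|\dot\varphi\|_{L^2(D)}$. Thus $\mathsf n$ is Lipschitz for the $L^2$ metric, and $\mathsf n\le C(1+\rho)$.

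Let $p$ be a homogeneous invariant polynomial of degree $k\ge1$. Since $p(\varphi)$ is holomorphic, $|p(\varphi)|^{2/k}$ is subharmonic. It is bounded by $C|\varphi|^2$, so $|p(\varphi)|\le C\mathsf n^k$ on a smaller disk. The supremum on that disk is a norm on any finite-dimensional space of meromorphic differentials. Hence the Hitchin map has polynomial growth.

By Noether normalization, some linear function is proper on the image curve. Its composition $u$ with the Hitchin map is nonconstant, proper, holomorphic and of polynomial growth. In particular $u$ is bounded on bounded sets. Closed bounded sets are therefore compact, and the metric is complete.
\end{proof}

\section{Ends of type \texorpdfstring{$D_4$}{D4} and the Torelli theorem}\label{sec:torelli}

For a lattice $\Gamma\subset\C$, the model of type $D_4$ is the end of $(\C\times\C/\Gamma)/\pm1$, with coordinates $(U,V)$ and forms
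\[
 \omega_I=\tfrac i2(\dd U\wedge\dd\bar U+\dd V\wedge\dd\bar V),\qquad\Omega_I=\dd U\wedge\dd V.
\]
An ALG chart has order $\delta>0$ if the $k$th derivatives of the difference between the given triple and the model triple are $O(|U|^{-\delta-k})$ for all $k$. For $|\zeta|=1$, the map
\begin{equation}\label{eq:rotation}
 (U,V)\longmapsto(\zeta^{-1}U,\zeta V)
\end{equation}
identifies the models for $\Gamma$ and $\zeta\Gamma$.

The fundamental group of the end is $\Gamma\rtimes_{-1}\Z$, and $\Gamma$ is the kernel of its map to first homology modulo torsion. A diffeomorphism between two such manifolds thus induces an isomorphism of their lattices, defined up to sign. An automorphism of the model triple is locally affine with linear part in $\SU(2)$, so it acts complex linearly on $\Gamma$.

We use the following results on instantons of type $D_4$.
\begin{enumerate}[label=(T\arabic*)]
\item There is always a chart of order two~\cite[Theorem~A]{CC19}.
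\item Two instantons with charts of the same order and the same model are related by a diffeomorphism that, near infinity, is an automorphism of the model triple~\cite[Theorem~E]{CV24}.
\item Two cohomologous triples on one manifold that have order two in the same chart are isomorphic~\cite[Theorem~1.5]{CVZ24}.
\item The period vector of every root is nonzero~\cite[Theorem~1.7]{CVZ24}.
\item The minimal resolution $Z_\Gamma$ of $(\C\times\C/\Gamma)/\pm1$ carries an instanton metric for which $(U,V)$ is an ALG chart~\cite{BM11}.
\end{enumerate}

By (T1), (T2) and (T5), every instanton with lattice $\Gamma$ can be regarded as a triple on $Z_\Gamma$ of order two in the chart $(U,V)$. The manifold $Z_\Gamma$ retracts onto a fiber of type $I_0^*$. This fiber consists of a central sphere $C_0$ and exceptional spheres $C_1,\dots,C_4$ indexed by the two-torsion points of $\C/\Gamma$. The intersection form on $H_2$ is thus negative semidefinite, and its radical is generated by the fiber class $F=2C_0+C_1+\dots+C_4$. The quotient $H_2/\Z F$ is the negative $D_4$ lattice.

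\begin{proposition}\label{prop:torelli}
Let $T:M\to M'$ be an orientation-preserving diffeomorphism between instantons of type $D_4$. Suppose that $T$ matches the cohomology classes of the triples and that the induced isomorphism $\Gamma\to\Gamma'$ is complex linear. Then $M$ and $M'$ are isomorphic as hyperk\"ahler manifolds.
\end{proposition}

\begin{proof}
The map $T$ preserves the fiber class and its area, so it acts on lattices by a unit complex number. Using~\eqref{eq:rotation}, we may take $\Gamma'=\Gamma$. Regard both triples as triples of order two on $Z_\Gamma$. Then $T$ acts on $\Gamma$ by a number $\zeta$ with $\zeta\Gamma=\Gamma$. The corresponding map~\eqref{eq:rotation} extends to $Z_\Gamma$. After pulling back the second triple by it, we may assume that $T$ acts trivially on $\Gamma$.

An isometry of $H_2$ fixing $F$ permutes the alcoves of the affine root system. Hence $T_*=w\pi$, where $w$ is a product of reflections in $C_0,\dots,C_4$ and $\pi$ permutes $C_1,\dots,C_4$.

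Since $H_1(Z_\Gamma)=0$, Lefschetz duality identifies the cokernel of the intersection map $H_2\to\Hom(H_2,\Z)$ with the first homology $\Z\oplus\Gamma/2\Gamma$ of the end. Thus $T$ acts trivially on the torsion of this cokernel. Reflections act trivially on the whole cokernel. In the basis $f_0,\dots,f_4$ dual to the spheres, the relations are $f_0=2f_j$ for $j\ge1$ and $2f_0=f_1+\dots+f_4$. The three nonzero torsion elements are
\[
 f_1-f_2=f_3-f_4,\qquad f_1-f_3=f_2-f_4,\qquad f_1-f_4=f_2-f_3 .
\]
The permutation $\pi$ fixes each of them, so it belongs to the Klein four-group. It is therefore induced by the translation of $V$ by a two-torsion point.

The reflections in the five spheres are induced by compactly supported Dehn twists. Consequently $T_*$ is induced by a diffeomorphism $T'$ that is a model automorphism near infinity. The pullback of the second triple by $T'$ has order two in the chart $(U,V)$ and is cohomologous to the first. Now apply (T3).
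\end{proof}

\section{The \texorpdfstring{$D_4$}{D4} family}\label{sec:family}

\subsection{Gauge theory and parabolic data}

Let $X=\PP^1\setminus\{p_1,\dots,p_4\}$. Give it a conformal metric that is cylindrical in the coordinates $z_j=z-p_j=e^{-t+i\theta_j}$ near the punctures, and let $W^k_\delta=e^{-\delta t}W^{k,2}$. Put $H=\diag(1,-1)$, and choose cutoffs $\chi_j$ with disjoint supports, equal to one near $p_j$. On the trivial $\SU(2)$ bundle over $X$, define
\[
 q_\xi=(A_\xi,\Phi_\xi)=\Bigl(\dd+\sum_j\chi_j\,i\alpha_jH\,\dd\theta_j,\ \sum_j\chi_j\,m_jH\frac{\dd z_j}{z_j}\Bigr).
\]
The gauge group $\cG$ consists of the maps $X\to\SU(2)$ that differ on each end from a constant diagonal matrix by an element of $W^2_\delta$. The space $\cM_\xi$ is the quotient by $\cG$ of the set of solutions of
\begin{equation}\label{eq:hitchin}
 F_A+[\Phi,\Phi^*]=0,\qquad\bar\partial_A\Phi=0,\qquad(A,\Phi)\in q_\xi+W^1_\delta.
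\end{equation}
For tangent vectors $(a,\varphi)$ and $(a',\varphi')$, with $\psi=\varphi+\varphi^*$ and $\psi'=\varphi'+\varphi'^*$, the hyperk\"ahler forms are
\begin{equation}\label{eq:forms}
 \omega_I=-\int_X\tr(a\wedge a'+\psi\wedge\psi'),\qquad
 \Omega_I=2i\int_X\tr(a^{0,1}\wedge\varphi'-a'^{\,0,1}\wedge\varphi).
\end{equation}
This is the normalization of~\cite{Cao26a}.

Write $2\alpha_j=k_j+y_j$ with $k_j\in\Z$ and $0\le y_j<1$. A \emph{parabolic Higgs bundle of type $\xi$} consists of a rank-two bundle $E$ on $\PP^1$ of degree $-\sum k_j$, a trace-free Higgs field $\Phi$ with at most simple poles at the $p_j$, and lines $L_j\subset E_{p_j}$ on which $\Res_{p_j}\Phi$ acts by $m_j$. In the model, if $e_\pm$ is the standard unitary frame, the holomorphic frame of $E$ is $|z_j|^{\alpha_j}e_+$, $z_j^{k_j}|z_j|^{-\alpha_j}e_-$, and the first vector spans $L_j$. The bundle is \emph{stable} if every $\Phi$-invariant line subbundle $E'$ satisfies
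\begin{equation}\label{eq:stability}
 \deg E'-\tfrac12\deg E+\tfrac12\sum_j\epsilon_jy_j<0,
\end{equation}
where $\epsilon_j=1$ if $E'_{p_j}=L_j$ and $\epsilon_j=-1$ otherwise.

The residue theorem on $E'$ gives $\epsilon\cdot m=0$, and the left side of~\eqref{eq:stability} is congruent to $\epsilon\cdot\alpha$ modulo $\Z$. For $\xi\in\cP$ it is therefore bounded away from zero, and semistability implies stability. The conditions in~\eqref{eq:domain} for $r=\pm2e_j$ say that $y_j>0$ or $m_j\ne0$. They ensure that the off-diagonal indicial roots of the gauge Laplacian are nonzero.

We quote the nonabelian Hodge theory of~\cite{Simpson90} and~\cite[Theorems~5.4 and~6.1]{BB04} in the following form. Its application to this range of tame data is carried out in~\cite[Proposition~2.3 and Section~4.2]{Cao26a}. The normalization $0\le\alpha_j\le1/2$ used there is reached by integer shifts of the weights and by exchanging $e_+$ and $e_-$.

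\begin{proposition}\label{prop:NAH}
Let $\xi\in\cP$, and let $\delta>0$ be sufficiently small, uniformly on compact subsets of $\cP$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every solution has stabilizer $\pm1$. If $R$ denotes the infinitesimal gauge action, then $R^*R:\Lie\cG\to W^0_\delta$ is an isomorphism. The quotient $\cM_\xi$ is a hyperk\"ahler four-manifold.
\item The points of $\cM_\xi$ correspond bijectively to the isomorphism classes of stable parabolic Higgs bundles of type $\xi$. A holomorphic family of these, written in frames adapted to the $L_j$ and to the residues, is locally carried to solutions by a continuous family of elements of the complexified gauge group. The induced map to $(\cM_\xi,I)$ is holomorphic.
\end{enumerate}
\end{proposition}

The pair $q_\xi$ depends affinely on $\xi$ and solves the equations near the punctures. The left sides of~\eqref{eq:hitchin} thus define a smooth map of $(\xi,(A,\Phi)-q_\xi)$ with values in $W^0_\delta$. At a solution, the operators $I_aR(R^*R)^{-1}$, for $I_a=I,J,K$, give a right inverse of its derivative in the second variable. By the implicit function theorem and the Coulomb slices, the spaces $\cM_\xi$ are the fibers of a smooth submersion $\cN\to\cP$, with smoothly varying hyperk\"ahler structures. By (b), decreasing $\delta$ does not change this family.

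\subsection{The Hitchin fibration}

Let $P_m$ be the polynomial of degree at most three with $P_m(p_j)=m_j^2Q'(p_j)^2$. The Hitchin map $u:\cN\to\C$ and the spectral curves $\Sigma_u$ are given by
\[
 -\det\Phi=(P_m+uQ)\,\frac{\dd z^2}{Q^2},\qquad \Sigma_u:\ y^2=P_m(z)+uQ(z).
\]
The substitution $y=\sqrt u\,y'$ gives
\begin{equation}\label{eq:rescaled}
 y'^2=Q(z)+P_m(z)/u .
\end{equation}
Thus $\Sigma_u$ is smooth for large $|u|$ and converges to $\Sigma_\infty=\{y^2=Q\}$, locally uniformly in $m$.

\begin{lemma}\label{lem:fibration}
For $\xi\in\cP$, the space $\cM_\xi$ is connected, and $u:\cM_\xi\to\C$ is proper and surjective with connected fibers. If $\Sigma_a$ is smooth, then $a$ is a regular value and the fiber is a component of $\Pic(\Sigma_a)$.
\end{lemma}

\begin{proof}
Replacing $(y_j)$ by a nearby generic rational point of $(0,1)^4$ does not change stability. For such weights, the moduli scheme of stable parabolic Higgs bundles whose residues preserve the flags is proper over the space of characteristic polynomials~\cite{Yokogawa93}. Prescribing the eigenvalues on the $L_j$ is a closed condition. By Proposition~\ref{prop:NAH}(b), this closed subscheme maps continuously onto $\cM_\xi$, so $u$ is proper.

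Suppose that $\Sigma_a$ is smooth. No residue vanishes, so the $L_j$ are determined by $\Phi$, and there is no invariant line. The spectral correspondence~\cite{BNR89} gives a holomorphic bijection from a component of $\Pic(\Sigma_a)$ onto the fiber.

Suppose that $\cM_\xi$ has a compact component. Since $\cN\to\cP$ is a submersion, so do all nearby $\cM_{\xi'}$. Choose $\xi'$ with $r\cdot m'\ne0$ for every $r\in\cR$. The flags are then determined by the residues, and every spectral curve is integral by the residue theorem. Each fiber is the holomorphic image of a one-dimensional compactified Jacobian. But $u$ is constant on a compact component, a contradiction.

Every component of $\cM_\xi$ is therefore noncompact and, by properness, maps onto $\C$. The general fiber is connected, so $\cM_\xi$ is connected, and Stein factorization shows that all fibers are connected. By Kodaira's classification, the fiber over a value with smooth spectral curve is a smooth elliptic curve with some multiplicity. That multiplicity is the order of its normal bundle~\cite[Lemma~III.8.3]{BHPV}, which is trivial by adjunction.
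\end{proof}

\subsection{The model at infinity}

\begin{proof}[Proof of Theorem~\ref{thm:D4}\textup{(a)}]
By Lemma~\ref{lem:fibration}, $\cM_\xi$ is a Hitchin moduli surface. By~\eqref{eq:rescaled}, the monodromy about infinity is induced by $y'\mapsto-y'$ and equals $-1$. The end thus has the nonabelian fundamental group $\Z^2\rtimes_{-1}\Z$. A complete flat hyperk\"ahler four-manifold is a quotient of $\R^4$ by translations, so $\cM_\xi$ is not flat. Proposition~\ref{prop:growth} and Theorem~\ref{thm:energy} show that it is ALG or ALG$^*$.

The ends in Table~\ref{tab:types} have fundamental groups $\Z^2\rtimes_B\Z$, where the monodromy $B$ does not have eigenvalue one. The group determines $B$ up to conjugacy and inversion, and $B=-1$ only for type $D_4$. Hence some rotation of the triple has an ALG chart of type $D_4$, with lattice $\Gamma$. The fundamental group of a distant Hitchin fiber $F_a$ is identified with $\Gamma$, so $F_a$ is homologous to the model fiber up to sign.

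The period vector of $F_a$ is $(\mathsf A,0,0)$. It follows that the first form of the rotated triple is $\pm\omega_I$. The changes of chart $(U,V)\mapsto(\bar U,\bar V)$ and $U\mapsto e^{i\phi}U$ realize all rotations that preserve this axis. We may thus assume that $(\omega_I,\omega_J,\omega_K)$ itself is asymptotic to the model triple.

Lift $F_a=\C/\Lambda_a$ to the double cover of the end on which $\dd V$ is defined. Write the harmonic part of $\dd V|_{F_a}$ as $b\,\dd\zeta+b'\dd\bar\zeta$. The map $\zeta\mapsto b\zeta+b'\bar\zeta$ is the identification of $\Lambda_a$ with $\Gamma$, and so $(|b|^2-|b'|^2)\mu(a)=\mathsf A$. The $(0,1)$-part of $\dd V$ tends uniformly to zero at infinity, and $F_a$ has fixed area. Therefore $|b'|^2\mu(a)\to0$ and $b'/b\to0$. We have shown that
\begin{equation}\label{eq:marked}
 F_a\longrightarrow\C/\Gamma\quad\text{as marked elliptic curves when }a\to\infty.
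\end{equation}
Since $F_a\cong\Sigma_a$, this gives $\C/\Gamma\cong\Sigma_\infty$.
\end{proof}

\subsection{Transport in the parameters}

\begin{lemma}\label{lem:transport}
The groups $H_2(\cM_\xi;\Z)$ form a constant local system $\bH$. For $\xi,\xi'\in\cP$, there is an orientation-preserving diffeomorphism $\cM_\xi\to\cM_{\xi'}$ that induces the identity on $\bH$ and a complex linear map on the lattices at infinity.
\end{lemma}

\begin{proof}
Through any point of $\cM_\xi$ passes a small holomorphic disk on which $u$ is nonconstant. Moving the disk to nearby parameters and taking winding numbers shows that $(\xi,u):\cN\to\cP\times\C$ is open. Its fibers are compact, connected and nonempty. Given a compact neighborhood of one fiber, all nearby fibers meet its interior and avoid its boundary, so they are contained in it. Thus the map is proper.

Along a compact path in $\cP$, it is a submersion where $|u|\ge R_0$, for some $R_0$. Lift the velocity of the path to a vector field that annihilates $u$ for large $|u|$. By properness its flow exists along the whole path. The same construction trivializes $\cN$ over small balls. The domain $\cP$ is the complement of a locally finite union of affine subspaces of codimension three. It is therefore connected and simply connected, and the local system is constant.

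Transport a basis of the first homology of the distant fibers along the path. For large real $a$, the period ratio $\tau(\xi,a)$ is continuous, and $j(\tau(\xi,a))\to j(\Sigma_\infty)$ uniformly along the path as $a\to\infty$. Each component of the preimage under $j$ of a small disk about $j(\Sigma_\infty)$ contains one preimage of its center. Hence $\lim_{a\to\infty}\tau(\xi,a)$ is constant along the path. By~\eqref{eq:marked}, the induced map of lattices is complex linear.
\end{proof}

\section{Periods on the whole parameter domain}\label{sec:periods}

\subsection{Affine variation}

The limits of a gauge transformation at the four punctures define a surjection $\cG\to(S^1)^4$, with kernel $\cG_0$. Dividing the solutions by $\cG_0$ gives a principal bundle $\widehat\cN\to\cN$ with group $(S^1)^4/\pm1$. For $\eta\in\Lie\cG$, write $i\eta_jH$ for its limit at $p_j$. Choose real connection forms $\vartheta_j$ with $\vartheta_j(R\eta)=\eta_j$. The classes
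\[
 c_j=-[\dd\vartheta_j]/\pi\in H^2(\cN;\R)
\]
are, up to sign, the first Chern classes of the line bundles associated with the characters $e^{2i\eta_j}$. We define $r:\bH\to\Z^4$ by $r(\gamma)=(\langle c_j,\gamma\rangle)_j$.

\begin{proposition}\label{prop:affine}
There are homomorphisms $n:\bH\to\R$ and $n':\bH\to\C$ such that, throughout $\cP$,
\begin{equation}\label{eq:affine}
 \frac1{4\pi^2}\int_\gamma(\omega_I,\Omega_I)=\bigl(r(\gamma)\cdot\alpha+n(\gamma),\ -2i\,r(\gamma)\cdot m+n'(\gamma)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Restrict to a line segment in $\cP$. Tangent vectors to the union of the configuration spaces have the form $s\dot q+b$, where $s\in\R$, the derivative $\dot q$ of $q_\xi$ is fixed and bounded, and $b\in W^1_\delta\subset L^1$. The integrands in~\eqref{eq:forms} vanish pointwise on the pair $(\dot q,\dot q)$. The integrals therefore converge and define gauge-invariant two-forms $\tilde\omega,\tilde\Omega$ on this union. These forms have constant coefficients, so they are closed.

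Let $(a,\varphi)$ be tangent to the space of solutions, with parameter variation $(\dot\alpha,\dot m)$. We pair it with $R\eta=(-\dd_A\eta,[\eta,\Phi])$ and integrate by parts. The interior terms vanish by the linearized equations. The boundary circles are oriented clockwise, and $\tr H^2=2$, so
\begin{align*}
 \tilde\omega(R\eta,(a,\varphi))&=\int_X\dd\tr(\eta a)=4\pi\sum_j\eta_j\dot\alpha_j,\\
 \tilde\Omega(R\eta,(a,\varphi))&=-2i\int_X\dd\tr(\eta\varphi)=-8\pi i\sum_j\eta_j\dot m_j.
\end{align*}
Both expressions vanish for $\eta\in\Lie\cG_0$, so the forms descend to $\widehat\cN$ over the segment. The same identities show that
\[
 \tilde\omega+4\pi\sum_j\dd(\alpha_j\vartheta_j),\qquad
 \tilde\Omega-8\pi i\sum_j\dd(m_j\vartheta_j)
\]
descend to closed forms on $\cN$ over the segment. Their integrals over a transported cycle are constant. On $\cM_\xi$ their classes are $[\omega_I]-4\pi^2\sum\alpha_jc_j$ and $[\Omega_I]+8\pi^2i\sum m_jc_j$. Since $\cP$ is open and connected, \eqref{eq:affine} follows.
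\end{proof}

\subsection{The roots}

\begin{lemma}\label{lem:roots}
We have $r(F)=0$ and $\gamma^2=-|r(\gamma)|^2/2$ for all $\gamma\in\bH$. The map $r$ sends the roots of $\bH/\Z F$ bijectively onto $\cR$.
\end{lemma}

\begin{proof}
The class $F$ is preserved by transport, and $\int_F\Omega_I=0$ for every $\xi$. Thus $r(F)=0$ by~\eqref{eq:affine}.

We compute $r$ on spheres obtained by varying a flag, as in~\cite[Section~6]{Cao26a}. Take $m=0$ and $2\alpha=(y,y,y,1+y)$ with $0<y<1/4$. This parameter lies in $\cP$. We have $\deg E=-1$, and~\eqref{eq:stability} says that every invariant line has negative degree. On $E=\cO\oplus\cO(-1)$, the lower-left entry of a Higgs field is a section of $\cO(1)$. Let $\Phi_j$ have a nonzero lower-left entry vanishing at $p_j$, with the other entries zero. Its only invariant line is $\cO(-1)$, and the automorphisms of $(E,\Phi_j)$ are scalar. The flag $L_j$ is arbitrary, and the other three flags are determined. We obtain four disjoint curves $S_j\subset\cM_\xi$, each the injective holomorphic image of $\PP(E_{p_j})$.

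A complex gauge transformation with limit $\diag(g,g^{-1})$ at $p_k$ acts on the graded lines $L_k$ and $E_{p_k}/L_k$ by $g$ and $g^{-1}$. By Proposition~\ref{prop:NAH}(b), the pullback of $c_k$ to a holomorphic family is therefore $\pm c_1(\Hom(E_{p_k}/L_k,L_k))$. On $S_j$ this line bundle has degree $-2$ for $k=j$ and is trivial otherwise. Hence $r(S_j)=\pm2e_j$.

In particular $S_j\notin\Z F$, so $S_j^2<0$, and adjunction gives $S_j^2=-2$. The $S_j$ thus form an orthogonal basis of $(\bH/\Z F)\otimes\R$, which proves the formula for $\gamma^2$. The $24$ roots of $\bH/\Z F$ map injectively to the set $\cR$ of integer vectors of length two, which also has $24$ elements.
\end{proof}

\subsection{The constant term}

\begin{proof}[Proof of Theorem~\ref{thm:D4}\textup{(b)}]
Let $\gamma$ be a root. The right side of~\eqref{eq:affine} vanishes on an affine subspace of $\R^4\times\C^4$ of codimension three. By Theorem~\ref{thm:D4}(a) and (T4), this subspace is disjoint from $\cP$. It is therefore one of the countably many subspaces removed in~\eqref{eq:domain}. The only multiples of $r(\gamma)$ in $\cR$ are $\pm r(\gamma)$, so $n(\gamma)\in\Z$ and $n'(\gamma)=0$. The roots generate $\bH$. Thus $n'=0$, the homomorphism $n$ is integral, and $k=n(F)$ is a positive integer.

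The loop $\diag(e^{-i\theta_1},e^{i\theta_1})$ is contractible in $\SU(2)$. It extends to a map $X\to\SU(2)$ equal to this loop near $p_1$ and to the identity near the other punctures. This map induces a hyperk\"ahler isomorphism $\cM_{(\alpha,m)}\cong\cM_{(\alpha+e_1,m)}$. Choose $m$ so that the numbers $r\cdot m$, $r\in\cR$, are distinct, and put $r_0=(1,1,1,1)$. The roots whose normalized complex period is $-2i\,r_0\cdot m$ form one coset $\gamma_0+\Z F$. Their normalized real periods form the set
\[
 r_0\cdot\alpha+n(\gamma_0)+k\Z .
\]
This set is an isomorphism invariant, while replacing $\alpha$ by $\alpha+e_1$ translates it by one. Hence $k=1$.

This proves~\eqref{eq:periods} and, with Lemma~\ref{lem:roots}, the assertion about the roots. Since $r$ identifies $(\bH/\Z F)\otimes\R$ with $\R^4$, formula~\eqref{eq:periods} is a bijection from $\R^4\times\C^4$ onto the homomorphisms sending $F$ to $(4\pi^2,0)$. Under it, nonvanishing on every root is exactly condition~\eqref{eq:domain}.
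\end{proof}

\section{Realization of the eleven types}\label{sec:realization}

\begin{proof}[Proof of Theorem~\ref{thm:D4}\textup{(c)}]
Let $M$ be an instanton of type $D_4$. Rotate its triple so that it is asymptotic to the model triple, and rescale so that $\C/\Gamma$ has area $4\pi^2$. Choose $p_1,\dots,p_4$ with $\Sigma_\infty\cong\C/\Gamma$, and choose any $\xi_0\in\cP$. By parts (a) and (b), the lattice of $\cM_{\xi_0}$ is a rotation of $\Gamma$. By~\eqref{eq:rotation}, (T1) and (T2), there is an orientation-preserving diffeomorphism $M\to\cM_{\xi_0}$ that is complex linear on the lattices.

Through this diffeomorphism the periods of $M$ define a homomorphism $\bH\to\R\times\C$. It sends $F$ to $(4\pi^2,0)$ and vanishes on no root, by (T4). By part (b), it is the period of some $\xi\in\cP$. Compose the diffeomorphism with the transport $\cM_{\xi_0}\to\cM_\xi$ of Lemma~\ref{lem:transport}. The composition satisfies the hypotheses of Proposition~\ref{prop:torelli}, so $M\cong\cM_\xi$.
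\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (i)$\Rightarrow$(ii) is Theorem~\ref{thm:D4}(c) for $D_4$. It is~\cite[Theorem~1.1]{Cao26a} for $A_0,A_1,A_2,D_0,\dots,D_3$ and~\cite[Theorem~1.6]{Cao26b} for $E_6,E_7,E_8$. In all eleven families the Hitchin map is proper onto an affine line, by Lemma~\ref{lem:fibration}, \cite[Section~6]{Cao26a} and~\cite[Theorems~1.1 and~1.4]{Cao26b}. This gives (ii)$\Rightarrow$(iii). Proposition~\ref{prop:growth} gives (iii)$\Rightarrow$(iv), and Theorem~\ref{thm:energy} gives (iv)$\Rightarrow$(i).
\end{proof}

The affine Weyl group of $D_4$, familiar from Okamoto's symmetries of the sixth Painlev\'e equation, preserves the isomorphism class of the $L^2$ metric.

\begin{corollary}\label{cor:weyl}
Let $\xi=(\alpha,m)\in\cP$, $r_0\in\cR$ and $k\in\Z$, and put
\[
 \xi'=\bigl(\alpha-\tfrac12(r_0\cdot\alpha+k)r_0,\ \ m-\tfrac12(r_0\cdot m)r_0\bigr).
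\]
Then $\xi'\in\cP$, and $\cM_{\xi'}\cong\cM_\xi$ as hyperk\"ahler manifolds.
\end{corollary}

\begin{proof}
Let $\gamma$ be the root with $(r(\gamma),n(\gamma))=(r_0,k)$. By~\eqref{eq:periods} and Lemma~\ref{lem:roots}, the period of $\xi'$ is the composition of the period of $\xi$ with the reflection in $\gamma$. In particular $\xi'\in\cP$. This reflection is a product of reflections in $C_0,\dots,C_4$, so it is induced by a compactly supported diffeomorphism of $\cM_\xi$. Compose that diffeomorphism with the transport to $\cM_{\xi'}$ and apply Proposition~\ref{prop:torelli}.
\end{proof}

\begin{remark}\label{rem:boundary}
Take $\alpha=0$ and $r\cdot m\ne0$ for all $r\in\cR$. By~\eqref{eq:periods}, every period of $\omega_I$ is an integral multiple of the fiber area. This property is invariant under homothety and under the rotations that preserve the axis of the fiber period. It fails whenever some $2\alpha_j\notin\Z$. These instantons are therefore not isomorphic to any member of the family with distinct weights at some pole, for any position of the four points.
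\end{remark}

\end{document}
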